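\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Non-vanishing of almost all even $L$-functions]{Non-vanishing of almost all even primitive $L$-functions of prime power level}
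\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{primitive forms, central values, modular symbols}
\subjclass[2020]{Primary: 11F67; Secondary: 11F33, 22E50}

\begin{abstract}
We prove that for almost all primes $p$ and every $\nu\geq 2$, the central $L$-value is non-zero for a proportion $1-o(1)$ of the even primitive forms of level $p^{\nu}$ and weight at most $(\log p)^{1+\epsilon}$. The number of exceptions is bounded uniformly in the prime, the exponent and the range of weights.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The $L$-function of a primitive form vanishes at the central point if the sign of its functional equation is $-1$. It is conjectured that among the forms with sign $+1$, called even, those with vanishing central value have density zero. Much of the work on moments of these $L$-functions is directed at this conjecture. In the level aspect it has given non-vanishing for one half of the even forms.

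We study level $N=p^{\nu}$, where $\nu\geq2$ and the prime $p$ tends to infinity. We obtain density one for almost all $p$, at the cost of an average over slightly more than $\log p$ weights.

Let $H_{2k}^{*}(N)$ be the set of primitive forms of weight $2k$, level $N$ and trivial character. For such a form $f$ let $L(s,f)=\sum\lambda_f(n)n^{-s}$ be its $L$-function, with centre $1/2$ and sign $\epsilon_f$. Put
\begin{equation}
Z(k,N)=\#\{f\in H_{2k}^{*}(N):\ \epsilon_f=1,\ L(1/2,f)=0\}.
\end{equation}
All implied constants in this paper are absolute.

\begin{thm}\label{thm:main}
There are numbers $c(p)\geq1$, indexed by the primes, such that
\begin{equation}\label{eq:cp}
\sum_{p\leq X}c(p)\ll X
\end{equation}
and such that for all primes $p$ and all integers $\nu\geq2$, $K\geq1$
\begin{equation}\label{eq:main}
\sum_{k\leq K}Z(k,p^{\nu})\ll K^2p^{\nu}\left(\frac{c(p)}{K}+\frac1p\right).
\end{equation}
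\end{thm}

The numbers $c(p)$ are defined in \eqref{def:cp}. By \eqref{eq:cp} they are $O(\log p)$ on average. The number of even forms in $H^*_{2k}(p^\nu)$ is asymptotic to $(2k-1)p^{\nu}/24$ as $p\to\infty$, uniformly in $k$ and $\nu$; see \cite{Ma1,Ma2}. Hence the following holds.

\begin{cor}\label{cor:main}
Let $\psi(p)\to\infty$ arbitrarily slowly. As $p\to\infty$ through a set of primes of relative density one,
\begin{equation}
\frac{\sum_{k\leq K}\#\{f\in H_{2k}^{*}(p^{\nu}):\ L(1/2,f)\neq0\}}
{\sum_{k\leq K}\#\{f\in H_{2k}^{*}(p^{\nu}):\ \epsilon_f=1\}}\longrightarrow1
\end{equation}
uniformly for $\nu\geq2$ and $K\geq\psi(p)\log p$.
\end{cor}

We compare this with earlier results.

First, Iwaniec and Sarnak \cite{IS} proved non-vanishing for one half of the even forms of large square-free level $N$ with $\phi(N)\sim N$. Prime power levels were treated by Rouymi \cite{Ro}, and then by Balkanova and Frolenkov, who used their formula for the twisted second moment \cite{BF1} to reach the same proportion.

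\begin{thm}(\cite{BF2})
Fix $k\geq1$ and $\nu\geq2$. As $p\to\infty$, the forms with $L(1/2,f)\neq0$ make up a harmonically weighted proportion at least $1/4-o(1)$ of $H^*_{2k}(p^\nu)$.
\end{thm}

In the family of corollary \ref{cor:main} the proportion among all forms tends to $1/2$, which is the largest possible value. For $K=(\log p)^{1+\epsilon}$ the weight changes the size of the family and the conductor only by powers of $\log p$.

Second, the known density theorems for low-lying zeros do not give density one even under the generalized Riemann hypothesis. They give $9/16$ of the even forms of square-free level \cite{ILS}, and a little more than $69\%$ after averaging over the level \cite{CLM}.

Finally, Jin \cite{Jin} has recently settled the case of level one by means of modular forms modulo $2$. Xue \cite{Xue} has adapted the method to quadratic twists of these forms.

\begin{thm}\label{thm:Jin}(theorem 1 of \cite{Jin})
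If $k$ is even and $f\in H^*_{2k}(1)$, then $L(1/2,f)\neq0$.
\end{thm}

Our proof transfers theorem \ref{thm:Jin} to large level. The central values of level one and weight $2r+2$, with $r$ odd, give rise to a finite abelian group $\EE_r$ of order $\exp(O(r^2\log r))$. Suppose that a positive proportion of the even forms of level $p^\nu$ and weight at most $2K$ have a central zero. We show that the order of $\EE_r$ then has $p$-adic valuation $\gg Kp$ on average over $p<r<2p$. The model is a $p$-adic power series, whose value at the origin is highly divisible when it has many zeros. The groups $\EE_r$ do not depend on $p$, so this can happen only for few primes once $K$ is large compared with $\log p$.

The congruences take place in completed homology \cite{Em} and are controlled by Pa\v{s}k\=unas's work \cite{Pa1,Pa2,Pa3} on the $p$-adic Langlands correspondence \cite{Co}. Theorem \ref{thm:N} is a representation-theoretic counterpart of the local sign decomposition of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO}, which suggested that even central values vary in a single $p$-adic family. The path $\{0,\infty\}$ was studied as an element of completed homology by Colmez and Wang \cite{CW}. Counting cusp forms through Iwasawa algebras follows Calegari and Emerton \cite{CE} and Fu \cite{Fu}, who keep $p$ fixed. For the transfer of non-vanishing by congruences in families of character twists see \cite{KN}.

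The method gives no lower bound of the form $L(1/2,f)\geq(\log N)^{-2}$, which the application to Landau--Siegel zeros in \cite{IS} would require. It does not treat a single fixed weight or the case $\nu=1$.

Sections \ref{sec:prelim} and \ref{sec:symbols} collect the local and the global tools. In section \ref{sec:torus} we describe functionals invariant under the diagonal torus, and in section \ref{sec:lattices} we construct the lattices that connect level $p^\nu$ with level one. Forms with a central zero are counted in sections \ref{sec:regular} and \ref{sec:irregular}. The estimates are combined in section \ref{sec:end}.

\section{Preliminary information}\label{sec:prelim}

Estimate \eqref{eq:main} is trivial for bounded $p$, so we assume $p>100$. Let $\F$ be a sufficiently large finite field of characteristic $p$ and $\OO$ its ring of Witt vectors. The length of an $\OO$-module is denoted by $\len$, and Pontryagin duality by $\vee$.

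Let $G=\PGL_2(\Q_p)$ and $G_0=\PGL_2(\Z_p)$. Let $I\subset G_0$ be the upper triangular Iwahori subgroup and $I_1$ its maximal pro-$p$ subgroup. Let $A$ be the diagonal torus and $A_0=A\cap G_0$. For $n\geq1$ let $A_n$ consist of the matrices $\mat a001$ with $a\in1+p^n\Z_p$. Put
\begin{equation*}
t=\mat p001,\qquad w=\mat0110,\qquad u(b)=\mat1b01.
\end{equation*}
Let $\omega$ be the character $\mat abcd\mapsto a/d\bmod p$ of $I$.

Let $V_r$ be the group of forms $F\in\Z[x,y]$ of degree $2r$. The group $\PGL_2$ acts by
\begin{equation*}
\mat abcd F=(ad-bc)^{-r}F(ax+cy,bx+dy).
\end{equation*}
The vector $x^ry^r$ is fixed by the diagonal torus. We write $W_r=V_r\otimes\OO$.

\subsection{Representations modulo $p$}
For the facts in this paragraph see \cite{BL,Br}. Let $j\in\Z/(p-1)\Z$ with $2j\neq0$, and choose $0<d<p-1$ with $d\equiv2j$. Put $\sigma_j=\Sym^d\F^2\otimes\det^{j-d}$. The group $I$ acts on $\sigma_j^{I_1}$ by $\omega^j$. The representation $\Ind_I^{G_0}\omega^j$ has length two, with socle $\sigma_{-j}$ and quotient $\sigma_j$. The algebra of endomorphisms of $\cInd_{G_0}^G\sigma_j$ is a polynomial ring $\F[\mathsf T]$. For $\lambda\in\F$ there is an exact sequence
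\begin{equation}\label{eq:BL}
0\longrightarrow\cInd_{G_0}^G\sigma_j\xrightarrow{\ \mathsf T-\lambda\ }\cInd_{G_0}^G\sigma_j\longrightarrow\pi(j,\lambda)\longrightarrow0.
\end{equation}
The $\pi(j,\lambda)$ are exactly the absolutely irreducible smooth representations of $G$ that contain $\sigma_j$. If $\lambda\neq0$, then $\pi(j,\lambda)$ is induced from a character of the upper triangular Borel subgroup that equals $\omega^{-j}$ on $A_0$, and its $G_0$-socle is $\sigma_j$. The representation $\pi(j,0)\cong\pi(-j,0)$ has $G_0$-socle $\sigma_j\oplus\sigma_{-j}$, and its space of $I_1$-invariants is $\omega^j\oplus\omega^{-j}$.

Consider the category of compact modules dual to the smooth, locally finite representations of $G$ on torsion $\OO$-modules. It contains the duals of all admissible representations. By \cite[section 1]{Pa2} it is the product of subcategories indexed by blocks, which are finite sets of irreducible representations. We write $Y_\B$ for the component of an object $Y$ in a block $\B$. The block of $\pi(j,0)$ has one member. If $\lambda\neq0$ and $2j\neq0,-2$, then the block of $\pi(j,\lambda)$ has exactly one other member, of the form $\pi(-1-j,\lambda')$ with $\lambda'\neq0$.

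We call $\B$ \emph{regular} if it contains a representation $\pi(j,\lambda)$ such that $j$ is odd or $\lambda=0$, and
\begin{equation}\label{eq:regular}
2j\not\equiv i\pmod{p-1}\quad\text{for }|i|\leq10.
\end{equation}
This member of $\B$ is unique and is denoted by $\pi_\B$.

If $V$ is a finitely generated $\OO$-module with a continuous action of $G_0$, put
\begin{equation}
Y(V)=(V\otimes_\OO Y)_{G_0}=\Hom_{G_0}(V,Y^\vee)^\vee.
\end{equation}
This is right exact in both variables. For a finite extension $E$ of $\OO[1/p]$ let $Y^*$ be the space of continuous $\OO$-linear maps $Y\to E$.

\begin{thm}\label{thm:Pas}(Pa\v{s}k\=unas)
Let $\B$ be a regular block and $R$ the centre of its category. Let $\pi\in\B$ and let $P$ be a projective envelope of $\pi^\vee$.
\begin{enumerate}
\item One has $R\cong\OO[[z_1,z_2,z_3]]$, and the map $R\to\End(P)$ is bijective. The composition factors of $\F\otimes_RP$ are the duals of the members of $\B$, each occurring once.
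\item The functor $V\mapsto P(V)$ is exact. Let $\sigma$ be an irreducible representation of $G_0$ over $\F$. If $\sigma$ does not embed in $\pi$, then $P(\sigma)=0$. Otherwise $P(\sigma)\cong R/\mathfrak p$ for an ideal $\mathfrak p$ with $R/\mathfrak p\cong\F[[z]]$.
\item Let $\kappa:R\to E$ be a homomorphism of $\OO$-algebras, and let $\rho$ be an absolutely irreducible infinite-dimensional smooth representation of $G$ over $E$. Then for all $r\geq0$ the $\kappa$-eigenspace $P^*[\kappa]$ satisfies
\begin{equation*}
\dim_E\Hom_G(V_r\otimes\rho,P^*[\kappa])\leq1.
\end{equation*}
\end{enumerate}
\end{thm}

Part (1) is proved in sections 6 and 8 of \cite{Pa2}. Part (2) is corollary 5.3 and theorem 6.6 of \cite{Pa3}; see also section 2.2 of \cite{HT}. Part (3) follows from proposition 4.14 of \cite{Pa3}, which gives the same bound for $G_0$-maps from the tensor product of $V_r$ with the type of $\rho$.

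\subsection{The Iwasawa algebra}
Let $\Lambda=\OO[[I_1]]$. Its maximal ideal $\fm$ contains $p$ and
\begin{equation*}
b_1=u(1)-1,\qquad b_2=\mat{1+p}001-1,\qquad b_3=\mat10p1-1.
\end{equation*}

\begin{lem}\label{lem:GK}
In the situation of theorem \ref{thm:Pas}, put $\bar P=\F\otimes_RP$. Then $\len(\bar P/\fm^n\bar P)\leq4n$ for all $n\geq1$.
\end{lem}
\begin{proof}
It suffices to filter $\bar P$ by $\Lambda$-submodules with four successive quotients, each cyclic over $\F[[b_1]]$ or over $\F[[b_3]]$. The group $I_1$ has two orbits on $\mathbf P^1(\Q_p)$, so the dual of a principal series is the direct sum of two such modules. By theorem 1.2 and proposition 4.7 of \cite{Pa1}, the dual of $\pi(j,0)$ embeds in a direct sum of four such modules. Submodules of cyclic $\F[[b_i]]$-modules are cyclic, and the claim follows from theorem \ref{thm:Pas}(1).
\end{proof}

\begin{lem}\label{lem:Laz}
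For integers $n_0,n_1,n_2,n_3\geq1$
\begin{equation*}
\fm^{2n_0+n_1+2n_2+n_3}\subset p^{n_0}\Lambda+b_1^{n_1}\Lambda+b_2^{n_2}\Lambda+b_3^{n_3}\Lambda.
\end{equation*}
\end{lem}
\begin{proof}
The group $I_1$ is $p$-valued. By \cite[III.2.3]{La}, the ring $\Lambda$ has a complete filtration in which $p,b_1,b_2,b_3$ have degrees $2,1,2,1$. The graded ring is the enveloping algebra of a Lie algebra over $\F[\bar p]$ with basis $\bar b_1,\bar b_2,\bar b_3$, where bars denote symbols. By the Poincar\'e--Birkhoff--Witt theorem, its quotient by the right ideal generated by $\bar p^{\,n_0}$ and the $\bar b_i^{n_i}$ is spanned by the monomials $\bar p^{\,m_0}\bar b_1^{m_1}\bar b_2^{m_2}\bar b_3^{m_3}$ with all $m_i<n_i$. This quotient therefore vanishes in degrees $\geq2n_0+n_1+2n_2+n_3$. Successive approximation gives the inclusion.
\end{proof}

\section{Primitive forms and modular symbols}\label{sec:symbols}

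Let $\Gamma=\PGL_2(\Z[1/p])$ and $\Gamma(1)=\PGL_2(\Z)$, so that $G=\Gamma G_0$ and $\Gamma\cap G_0=\Gamma(1)$. Let $\Delta$ be the group of divisors of degree zero on $\mathbf P^1(\Q)$. As a $\Gamma(1)$-module it is generated by $\{0,\infty\}=(\infty)-(0)$; see \cite{Man}.

Consider the functions $\Phi:\Delta\times G\to\OO[1/p]/\OO$ that are additive in the first variable, continuous in the second, and satisfy
\begin{equation}\label{eq:Phi}
\Phi(\gamma\delta,\gamma g)=\Phi(\delta,g)\quad\text{for }\gamma\in\Gamma.
\end{equation}
The group $G$ acts on them by right translation. Such a function is determined by the restriction of $\Phi(\{0,\infty\},\cdot)$ to $G_0$, so this representation is smooth and admissible. Let $M$ be its Pontryagin dual. It has components in finitely many blocks, and we choose $\F$ so that all their members are absolutely irreducible. The space $M^*$ consists of the $E$-valued functions with the same three properties. Frobenius reciprocity gives
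\begin{equation}\label{eq:MV}
M(V)=(\Delta\otimes V)_{\Gamma(1)}.
\end{equation}
In particular, $M(V)$ is a quotient of the $\OO$-module $V$.

For $p\nmid m$ define $T_m\Phi(\delta,g)=\sum_\alpha\Phi(\alpha\delta,\alpha g)$. Here and below $\alpha$ runs over the integer matrices $\mat ab0d$ with $ad=m$ and $0\leq b<d$. These operators commute with $G$ and act on $M$ by duality.

\subsection{Winding elements}
For an object $Y$ let
\begin{equation}
\NN(Y)=\{\xi\in Y_{A_0}:\ t\xi=\xi,\ w\xi=-\xi\},
\end{equation}
where $Y_{A_0}$ denotes the coinvariants. For $g\in\PGL_2(\Q)$ let $[g]\in M$ be the evaluation $\Phi\mapsto\Phi(g\{0,\infty\},g)$. Then $[\gamma g]=[g]$ for $\gamma\in\Gamma$.

Let $D$ be $1$ or a positive fundamental discriminant, and assume that the Kronecker character satisfies $\chi_D(p)=1$. Put
\begin{equation}
e_D=\sum_{b\bmod D}\chi_D(b)[u(b/D)].
\end{equation}

\begin{lem}\label{lem:eD}
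The image of $e_D$ in $M_{A_0}$ lies in $\NN(M)$.
\end{lem}
\begin{proof}
We have $t[u(b/D)]=[u(b/D)t^{-1}]=[u(pb/D)]$, and so $te_D=e_D$. The involution $w_D=\mat0{-1}{D^2}0$ lies in $wA_0$ and satisfies $w_D[g]=-[gw_D]$. If $bb'\equiv-1\pmod D$, then
\begin{equation*}
u(b/D)w_D=\begin{pmatrix}b&-(bb'+1)/D\\D&-b'\end{pmatrix}u(b'/D)
\end{equation*}
in $\PGL_2(\Q)$, and the first factor has determinant one. Since $\chi_D(-1)=1$, we get $w_De_D=-e_D$.
\end{proof}

Fix an embedding $\overline\Q\to\overline\Q_p$. Only finitely many primitive forms are considered at a time, and we let $E$ contain their coefficients. For $f\in H^*_{2k}(p^\nu)$ let $\rho_f$ be the local component at $p$ of its automorphic representation, realized over $E$. Let $G_0(p^\nu)\subset G_0$ be the subgroup of matrices that are upper triangular modulo $p^\nu$.

\begin{lem}\label{lem:Pif}
Let $f\in H^*_{2k}(p^\nu)$. The space $M^*$ contains a representation $\Pi_f\cong V_{k-1}\otimes\rho_f$ with the following properties.
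\begin{enumerate}
\item The operator $T_m$ acts on $\Pi_f$ by $\sqrt m\lambda_f(m)$.
\item One has $\Pi_f\subset M_\B^*$ for some block $\B$, and the centre of its category acts on $\Pi_f$ by scalars.
\item There is an $A_0$-invariant vector $\Phi_f\in\Pi_f$ such that, for each $D$ as above, $\Phi_f(e_D)=0$ if and only if $L(1/2,f\otimes\chi_D)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $r=k-1$, and let $U\subset G_0$ be an open subgroup. By \eqref{eq:MV}, the space $\Hom_U(W_r,M^*)$ consists of the modular symbols of weight $2k$ and level $U$ that are invariant under complex conjugation. By the Eichler--Shimura isomorphism and strong multiplicity one, the eigenspace of $f$ in it is $\rho_f^U$. Passing to the limit over $U$, we see that the locally $V_r$-algebraic vectors with the eigenvalues in (1) form a single copy $\Pi_f$ of the absolutely irreducible representation $V_r\otimes\rho_f$. The block projections and the centres commute with $G$ and with all $T_m$. They therefore preserve $\Pi_f$, and (2) follows from Schur's lemma.

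The modular symbol of $f$ is
\begin{equation*}
\{a,b\}\otimes F\longmapsto\int_a^bf(z)F(-1,z)\,dz.
\end{equation*}
Add its translate by $\mat{-1}001$ and divide by a period, to obtain a symbol $\varphi_f$ with values in the coefficient field of $f$. Since $G=\Gamma G_0(p^\nu)$, there is a unique $\Phi_f\in\Pi_f$ with
\begin{equation*}
\Phi_f(\delta,g)=\varphi_f(\delta\otimes g(x^ry^r))\quad\text{for }g\in G_0(p^\nu).
\end{equation*}
It is $A_0$-invariant. The algebraic number $\Phi_f(e_D)$ is a non-zero multiple of
\begin{equation*}
\sum_{b\bmod D}\chi_D(b)\int_{b/D}^{i\infty}f(z)(z-b/D)^{k-1}dz,
\end{equation*}
and hence of $L(1/2,f\otimes\chi_D)$.
\end{proof}

We say that $f$ belongs to the block in (2).

\begin{lem}\label{lem:FH}(theorem B of \cite{FH})
If $f\in H^*_{2k}(p^\nu)$ and $\epsilon_f=1$, then $L(1/2,f\otimes\chi_D)\neq0$ for some positive fundamental discriminant $D$ with $\chi_D(p)=1$.
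\end{lem}

\subsection{Forms of level one}
Let $r\geq3$ be odd and $d_r=\#H^*_{2r+2}(1)$, so that $d_r\leq(r+1)/6$. Define
\begin{equation}\label{def:Er}
\begin{gathered}
s_m=m^r\sum_\alpha\alpha\{0,\infty\}\otimes\alpha(x^ry^r),\\
\EE_r=(\Delta\otimes V_r)_{\Gamma(1)}\big/\langle s_1,\ldots,s_{d_r}\rangle.
\end{gathered}
\end{equation}
The abelian group $\EE_r$ does not depend on $p$.

\begin{lem}\label{lem:Er}
The group $\EE_r$ is finite, and $\log\#\EE_r\ll r^2\log r$.
\end{lem}
\begin{proof}
Since $r$ is odd, the Eisenstein symbol changes sign under $\mat{-1}001$. Hence the symbols $\varphi_f$ with $f\in H^*_{2r+2}(1)$ form a basis of the complex dual of $(\Delta\otimes V_r)_{\Gamma(1)}$. We have
\begin{equation*}
\varphi_f(s_m)=m^{r+1/2}\lambda_f(m)\varphi_f(s_1),
\end{equation*}
and $\varphi_f(s_1)\neq0$ by theorem \ref{thm:Jin}. A cusp form of level one and weight $2r+2$ is determined by its first $d_r$ coefficients. So the matrix $(\varphi_f(s_m))_{f,\,m\leq d_r}$ is invertible and $\EE_r$ is finite.

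By \cite{Man}, the map $F\mapsto\{0,\infty\}\otimes F$ identifies $(\Delta\otimes V_r)_{\Gamma(1)}$ with the quotient of $V_r$ by the images of
\begin{equation*}
1-\mat{-1}001,\qquad1+\mat0{-1}10,\qquad1+\mat0{-1}1{-1}+\mat{-1}1{-1}0.
\end{equation*}
In the basis of monomials these relations have coefficients $O(4^r)$. By continued fractions, each $\alpha\{0,\infty\}$ is a sum of $O(m)$ paths $\gamma\{0,\infty\}$, where $\gamma\in\Gamma(1)$ has entries $O(m)$. The entries of $\gamma^{-1}\alpha$ are then $O(m^2)$. Thus for $m\leq d_r$ the element $s_m$ is represented by a polynomial with coefficients $\exp(O(r\log r))$. The order of $\EE_r$ divides every minor of order $2r+1$ of the matrix of all these relations, and some such minor is non-zero. Hadamard's inequality gives the bound.
\end{proof}

With $v_p$ the $p$-adic valuation, we put
\begin{equation}\label{def:cp}
c(p)=1+\frac1{p^2}\sum_{\substack{p<r<2p\\ r\text{ odd}}}v_p(\#\EE_r).
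\end{equation}

\section{Functionals invariant under the torus}\label{sec:torus}

In sections \ref{sec:torus}--\ref{sec:regular}, $\B$ is a regular block, $R$ is the centre of its category, and $P$ is a projective envelope of $\pi_\B^\vee$.

\begin{thm}\label{thm:N}
There is $\xi\in\NN(P)$ such that the map
\begin{equation*}
\Hom(P,Y)\longrightarrow\NN(Y),\qquad\phi\longmapsto\phi(\xi),
\end{equation*}
is bijective for every object $Y$ in the category of $\B$.
\end{thm}

The proof rests on a computation on the tree of $G$.

\begin{lem}\label{lem:tree}
Let $\pi=\pi(j,\lambda)$ with $2j\neq0$. Then $\pi_{A_0}=0$, and $\pi^{A_0}$ is a free $\F[t^{\pm1}]$-module. If $\lambda\neq0$, then $\pi^{A_0}/(t-1)$ is a line on which $w$ acts by $(-1)^j$. If $\lambda=0$, it is a plane on which $w$ has both eigenvalues $\pm1$.
\end{lem}
\begin{proof}
Write $C=\cInd_{G_0}^G\sigma_j=\bigoplus_vC_v$, where $v$ runs over the vertices $G/G_0$ of the tree. Identify $C_v$ with the binary forms of degree $d$, and the neighbours $v'$ of $v$ with the linear forms up to scalars. Let $l_{vv'}\subset C_v$ be the line spanned by the $d$-th power of the linear form $v'$, and let $q_{vv'}$ be the quotient of $C_v$ by the multiples of this form. The map $l_{vv'}\to q_{vv''}$ is non-zero if and only if $v'\neq v''$. The operator $\mathsf T$ is the sum, over all oriented edges, of maps
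\begin{equation}\label{eq:edge}
C_v\longrightarrow q_{vv'}\xrightarrow{\ \sim\ }l_{v'v}\subset C_{v'}.
\end{equation}

Let $g_n=\mat{p^n}101$ and $v_n=g_nG_0$. The vertices $v_0,v_1,\ldots$ form a ray leaving the apartment of $A$. They represent the $A$-orbits, and the stabilizer of $v_n$ is $A_n$. Therefore
\begin{equation*}
C^{A_0}=\bigoplus_{n\geq0}\mathcal I_n,\qquad C_{A_0}=\bigoplus_{n\geq0}\mathcal J_n,
\end{equation*}
where $\mathcal I_n=\F[t^{\pm1}]\otimes C_{v_n}^{A_n}$ and $\mathcal J_n=\F[t^{\pm1}]\otimes(C_{v_n})_{A_n}$.

For $n\geq1$ we have
\begin{equation*}
g_n^{-1}\mat{1+p^n}001g_n=\mat{1+p^n}101,\qquad g_n^{-1}wg_n=\mat{-1}0{p^n}1.
\end{equation*}
So the invariants and coinvariants of $A_n$ in $C_{v_n}$ are $l_{v_nv_{n-1}}$ and $q_{v_nv_{n-1}}$, and $w$ acts on both by $(-1)^j$. Now let $n=0$. As $d<p-1$, the only monomial that can be fixed by $A_0$ is $(xy)^{d/2}$. The invariants and coinvariants are either both zero or both spanned by this monomial, on which $w$ acts by $(-1)^j$. Put $n_0=1$ in the first case and $n_0=0$ in the second.

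By \eqref{eq:edge}, $\mathsf T$ maps $\mathcal I_n$ isomorphically onto $\mathcal I_{n+1}$ for $n\geq n_0$. Indeed, an invariant vector in $C_{v_n}$ has non-zero image in $q_{v_nv'}$ exactly when $v'$ is farther from the apartment than $v_n$.

Similarly, $\mathsf T$ maps $\mathcal J_{n+1}$ isomorphically onto $\mathcal J_n$ for $n\geq n_0$, and it kills $\mathcal J_{n_0}$. To see this, note that the components of \eqref{eq:edge} directed away from the apartment, or along it, vanish in the coinvariants. The component directed towards the apartment has image $l_{v_nv_{n+1}}$. This line maps onto $(C_{v_n})_{A_n}$; for $n=0$ the reason is that $p\nmid\binom d{d/2}$.

It follows that $\mathsf T-\lambda$ has cokernel $\mathcal I_{n_0}$ on $C^{A_0}$. On $C_{A_0}$ it is surjective, with kernel $\mathcal J_{n_0}$ if $\lambda=0$ and zero otherwise. Let $a$ be a topological generator of $A_0$. The snake lemma for the action of $a-1$ on \eqref{eq:BL} gives $\pi_{A_0}=0$ and an exact sequence of $\F[t^{\pm1}]$-modules
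\begin{equation*}
0\to\coker(\mathsf T-\lambda\mid C^{A_0})\to\pi^{A_0}\to\ker(\mathsf T-\lambda\mid C_{A_0})\to0.
\end{equation*}
The outer terms are free, and $w$ acts by $(-1)^j$ on their quotients by $t-1$. The first map commutes with $w$. The second anticommutes with $w$, because $(a-1)w=-wa^{-1}(a-1)$. This proves the lemma.
\end{proof}

\subsection{Proof of theorem \ref{thm:N}}
Let $\tau$ be a locally finite representation with composition factors in $\B$. By lemma \ref{lem:tree}, induction on the length and passage to direct limits, $a-1$ is surjective on $\tau$ and $t-1$ is injective on $\tau^{A_0}$. Hence the functor $\tau\mapsto\tau^{A_0}/(t-1)$ is exact. The part on which $w=-1$ is dual to $\NN(\tau^\vee)$. So $\NN$ is exact on the category of $\B$, and it commutes with inverse limits.

The integers $j$ and $-1-j$ have opposite parity. By lemma \ref{lem:tree}, the space $\NN(\pi_\B^\vee)$ is therefore a line, and $\NN$ vanishes on the dual of the other member of $\B$, if there is one. Choose $\xi\in\NN(P)$ lifting a generator of this line. Then $\phi\mapsto\phi(\xi)$ is a morphism of exact functors that is bijective on irreducible objects. It is bijective on objects of finite length by induction, and on all objects by passage to the inverse limit.\qed

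\section{Lattices of level one}\label{sec:lattices}

Let $\theta=x^py-xy^p$. Modulo $p$, a linear substitution multiplies $\theta$ by its determinant. Let $W_r'\subset W_r$ be the set of forms whose reduction is divisible by $\theta$. It is a $G_0$-stable lattice containing $pW_r$.

\begin{thm}\label{thm:lattice}
There are an odd integer $r$ with $p<r<2p$, a lattice $W\in\{W_r,W_r'\}$ and an ideal $\fa\subset R$ such that
\begin{enumerate}
\item $\fa$ is generated by two elements;
\item $\fa^2P\subset\fm P$;
\item $Y(W)\cong\Hom(P,Y)/\fa\Hom(P,Y)$ for all $Y$ in the category of $\B$.
\end{enumerate}
\end{thm}

We begin with the choice of the lattice.

\begin{lem}\label{lem:choice}
One can choose $r$ and $W$ as in theorem \ref{thm:lattice} with the following properties.
\begin{enumerate}
\item For $\pi\in\B$, the dimension of $\Hom_{G_0}(W,\pi)$ is one if $\pi=\pi_\B$ and zero otherwise.
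\item Every irreducible $G_0$-subrepresentation of a member of $\B$ occurs exactly once as a composition factor of $W/pW$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\pi_\B=\pi(j,\lambda)$. If $j$ is odd, take $r\equiv-j\pmod{p-1}$ and $W=W_r$. If $j$ is even, so that $\lambda=0$, take $r\equiv1-j\pmod{p-1}$ and $W=W_r'$. In both cases there is such an $r$ with $p<r<2p$, and it is odd.

Filter $W_r/pW_r$ by divisibility by $\theta^i$. Only $0\leq i\leq3$ occur. If $2r-i(p+1)\geq p$, which holds for $i=0,1$, then evaluation on $\F_p^2\setminus\{0\}$ identifies the $i$-th quotient with $\Ind_I^{G_0}\omega^{i-r}$. If $0\leq2r-i(p+1)<p$, the $i$-th quotient is $\sigma_{r-i}$. By \eqref{eq:regular} the eight classes $\pm(r-i)$ are distinct modulo $p-1$. Hence $W_r/pW_r$ has no repeated composition factor, and $\sigma_{\pm r}$ and $\sigma_{\pm(r-1)}$ all occur. The lattice $W'_r$ has the same composition factors modulo $p$, and (2) follows.

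In both cases $W/pW$ maps onto $\Ind_I^{G_0}\omega^j$, and the kernel has no composition factor $\sigma_{\pm j}$. If $\lambda=0$, every $G_0$-map $W\to\pi_\B$ therefore factors through $\Ind_I^{G_0}\omega^j$. By Frobenius reciprocity these maps form a line.

Let $\lambda\neq0$. The socle $\sigma_j$ of $\pi_\B$ is a quotient of $W/pW$ and occurs in it once, so $\Hom_{G_0}(W,\pi_\B)$ is a line. The other member of $\B$ is induced from a character equal to $\omega^{1+j}=\omega^{1-r}$ on $A_0$. It remains to show that $\omega^{1-r}$ does not occur in the coinvariants of $u(1)$ on $W_r/pW_r$. The term of highest degree in $y$ of $(u(1)-1)x^{2r-m}y^m$ is $mx^{2r-m+1}y^{m-1}$ if $p\nmid m$. So the coinvariants are spanned by the monomials $x^{2r-m}y^m$ with $m\in\{p-1,2p-1,3p-1,2r\}$, $m\leq 2r$. Their characters are among $\omega^r,\omega^{r-1},\omega^{r-2},\omega^{-r}$, and none of these equals $\omega^{1-r}$.
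\end{proof}

\subsection{Proof of theorem \ref{thm:lattice}}
Take $W$ from lemma \ref{lem:choice}. Choose $\eta\in P(W)$ lifting a generator of the line $\pi_\B^\vee(W)$, and consider
\begin{equation}\label{eq:eta}
\Hom(P,Y)\longrightarrow Y(W),\qquad\phi\longmapsto\phi(\eta).
\end{equation}
By lemma \ref{lem:choice}(1) this map is surjective for irreducible $Y$. The source is exact in $Y$ and the target is right exact. So the map is surjective for $Y$ of finite length, and then for all $Y$ by compactness. For $Y=P$ we obtain $P(W)\cong R/\fa$ for an ideal $\fa$.

By theorem \ref{thm:Pas}(2) and lemma \ref{lem:choice}(2), the ring $R/\fa$ has no $p$-torsion, and $R/(\fa,p)$ has a filtration with $h$ successive quotients of the form $R/\mathfrak p\cong\F[[z]]$. Here $h=2$ if $\lambda=0$ and $h=1$ otherwise. A vector space is not a union of two proper subspaces, so some $z\in R$ maps to a uniformizer of each of these quotients. Then $p,z$ is a regular sequence on $R/\fa$, and $R/\fa$ is free of rank $h$ over $\OO[[z]]$. Write $R=\OO[[z,z_1,z_2]]$ in such a way that $1,\ldots,z_1^{h-1}$ is a basis. The two relations that express $z_1^h$ and $z_2$ in this basis generate $\fa$. This proves (1).

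Next,
\begin{equation*}
P/\fm P=P(\F[G_0/I_1])=\bigoplus_{i\bmod p-1}P(\Ind_I^{G_0}\omega^i).
\end{equation*}
Each $\Ind_I^{G_0}\omega^i$ has two composition factors $\sigma$. Each $P(\sigma)$ is zero or a subquotient of $P(W)$, and so is killed by $\fa$. This proves (2).

The map \eqref{eq:eta} induces a surjection
\begin{equation}\label{eq:eta2}
\Hom(P,Y)/\fa\Hom(P,Y)\longrightarrow Y(W),
\end{equation}
which is bijective for $Y=P$. Suppose that $\B$ has a second member, and let $P'$ be a projective envelope of its dual. Then $R/\fa=\OO[[z]]$. By theorem \ref{thm:Pas}(1), the space $\F\otimes_R\Hom(P,P')=\Hom(P,\F\otimes_RP')$ is a line. Hence there are surjections
\begin{equation*}
\OO[[z]]\longrightarrow\Hom(P,P')/\fa\Hom(P,P')\longrightarrow P'(W).
\end{equation*}
By theorem \ref{thm:Pas}(2) and lemma \ref{lem:choice}(2), the module $P'(W)$ has no $p$-torsion and is infinite modulo $p$. No proper quotient of $\OO[[z]]$ has both properties. Thus \eqref{eq:eta2} is bijective for $Y=P'$ as well. Both sides of \eqref{eq:eta2} are right exact and commute with products, and every $Y$ has a presentation by products of these projective envelopes. This proves (3).\qed

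\section{Central zeros: regular blocks}\label{sec:regular}

Let $Z_{\mathrm{reg}}(k,p^\nu)$ be the number of forms counted by $Z(k,p^\nu)$ that belong to regular blocks. In this section we prove the following estimate.

\begin{thm}\label{thm:reg}
For $\nu\geq2$ and $K\geq1$
\begin{equation}
\sum_{k\leq K}(2k-1)Z_{\mathrm{reg}}(k,p^\nu)\ll K^2p^\nu c(p).
\end{equation}
\end{thm}

\subsection{The quotient $Q_\B$}
By lemma \ref{lem:eD} and theorem \ref{thm:N}, for each $D$ there is a map $\phi_D:P\to M_\B$ such that $\phi_D(\xi)$ is the image of $e_D$ in $(M_\B)_{A_0}$. Define
\begin{equation*}
Q_\B=M_\B\Big/\sum_{p\nmid m}T_m\phi_1(P).
\end{equation*}
The sum is closed because $M$ is a noetherian $\Lambda$-module. With $\fa$ as in theorem \ref{thm:lattice}, put
\begin{equation*}
S_\B=\Hom(P,Q_\B),\qquad\ell_\B=\len(S_\B/\fa S_\B).
\end{equation*}

\begin{lem}\label{lem:ell}
One has $\sum_\B\ell_\B\ll p^2c(p)$, the sum being over all regular blocks.
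\end{lem}
\begin{proof}
The module $Q=\bigoplus_\B Q_\B$ is a quotient of $M$, and every $T_me_1$ has image zero in $Q_{A_0}$. Let $r$ be odd with $p<r<2p$. Since $x^ry^r$ is fixed by $A_0$, the element $x^ry^r\otimes T_me_1$ vanishes in $Q(W_r)$. Under \eqref{eq:MV} this element corresponds to $m^{-r}s_m$. As $d_r<p$, it follows that $Q(W_r)$ is a quotient of $\EE_r\otimes\OO$. Hence
\begin{equation*}
\len Q(W_r)\leq v_p(\#\EE_r).
\end{equation*}
Right exactness and \eqref{eq:MV} also give
\begin{equation*}
\len Q(W_r')\leq\len Q(pW_r)+\len M(W_r'/pW_r)\leq v_p(\#\EE_r)+2r+1.
\end{equation*}
By theorem \ref{thm:lattice}(3), each $\ell_\B$ equals $\len Q_\B(W_r)$ or $\len Q_\B(W_r')$ for some such $r$. Summing over $r$ and using \eqref{def:cp}, we obtain the bound.
\end{proof}

In particular $\ell_\B$ is finite, so $S_\B$ is finitely generated over $R$. Put $\widetilde Q_\B=S_\B\otimes_RP$. Evaluation gives a $G$-map $\widetilde Q_\B\to Q_\B$.

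Let $\mathcal F_\B$ be the set of even primitive forms of level $p^\nu$ and weight at most $2K$ that belong to $\B$ and satisfy $L(1/2,f)=0$.

\begin{lem}\label{lem:embed}
The representation $\bigoplus_{f\in\mathcal F_\B}\Pi_f$ embeds in $\widetilde Q_\B^*$.
\end{lem}
\begin{proof}
Let $f\in\mathcal F_\B$, and let $\kappa$ be the character by which $R$ acts on $\Pi_f$. Choose $D$ by lemma \ref{lem:FH}. The transposes $\phi_1^*$ and $\phi_D^*$ map $\Pi_f$ to $P^*[\kappa]$. By lemma \ref{lem:Pif}(3),
\begin{equation*}
(\phi_D^*\Phi_f)(\xi)=\Phi_f(e_D)\neq0,\qquad(\phi_1^*\Phi_f)(\xi)=\Phi_f(e_1)=0.
\end{equation*}
The first relation and theorem \ref{thm:Pas}(3) show that on $\Pi_f$ the map $\phi_1^*$ is a scalar multiple of $\phi_D^*$. The second shows that the scalar is zero. Thus all of $\Pi_f$ annihilates $\phi_1(P)$. Being stable under the $T_m$, it lies in $Q_\B^*$.

The representations $\Pi_f$ are irreducible and have distinct systems of Hecke eigenvalues, so their sum is direct. The kernel of $Q_\B^*\to\widetilde Q_\B^*$ is stable under $G$ and the $T_m$. If it met this sum non-trivially, it would contain some $\Pi_f$. This is impossible, because $\phi_D$ defines an element of $S_\B$ and $\phi_D^*\Phi_f\neq0$.
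\end{proof}

\subsection{Lengths of quotients}
In the rest of this section we write $Y=\widetilde Q_\B$.

\begin{lem}\label{lem:cube}
For $n\geq1$ one has $\len(Y/\fm^nY)\ll\ell_\B n^3$.
\end{lem}
\begin{proof}
The actions of $R$ and $\Lambda$ commute, so $\fa^{2n}P\subset\fm^nP$ by theorem \ref{thm:lattice}(2). Hence
\begin{equation*}
Y/\fm^nY=(S_\B/\fa^{2n}S_\B)\otimes_R(P/\fm^nP).
\end{equation*}
The ideal $\fa^i$ has $i+1$ generators, so the first factor has length at most $n(2n+1)\ell_\B$. By lemma \ref{lem:GK} each of its composition factors contributes at most $4n$ to the length of the tensor product.
\end{proof}

For $i\geq0$ define the $\OO$-submodule
\begin{equation*}
Y_i=p^KY+b_1^{3K}Y+b_2^{3K}Y+b_3^{Ki}Y.
\end{equation*}

\begin{lem}\label{lem:box}
One has $\len(Y/Y_i)\ll i\,\ell_\B K^3$.
\end{lem}
\begin{proof}
By lemma \ref{lem:Laz},
\begin{equation*}
b_3^{Ki}\fm^{12K}Y\subset\fm^{11K+K(i+1)}Y\subset Y_{i+1}.
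\end{equation*}
So multiplication by $b_3^{Ki}$ induces an $\OO$-linear surjection of $Y/\fm^{12K}Y$ onto $Y_i/Y_{i+1}$. Since $Y_0=Y$, the claim follows from lemma \ref{lem:cube}.
\end{proof}

\begin{lem}\label{lem:lower}
Let $q=p^{\nu-1}$, and let $2k_f$ denote the weight of $f$. Then
\begin{equation*}
\len(Y/Y_{3q})\geq K(p-1)\sum_{f\in\mathcal F_\B}(2k_f-1).
\end{equation*}
\end{lem}
\begin{proof}
Let $U$ be the group generated by $u(1)$, $\mat{1+p}001$ and $\mat10{p^\nu}1$. Let $\chi$ be a character of $\Q_p^\times$ trivial on $p$ and on $1+p\Z_p$. Since $\nu\geq2$, the conductor of $\rho_f\otimes\chi$ divides $p^\nu$. Its new vector, viewed in $\rho_f$, is fixed by $U$ and transforms under $A_0$ by $\chi^{-1}$. There are $p-1$ choices of $\chi$, so $\dim\rho_f^U\geq p-1$.

Put
\begin{equation*}
\beta_1=b_1^{2K},\quad\beta_2=\prod_{|i|<K}\bigl(1+b_2-(1+p)^i\bigr),\quad\beta_3=\bigl((1+b_3)^q-1\bigr)^{2K},
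\end{equation*}
and $Y'=Y/(\beta_1Y+\beta_2Y+\beta_3Y)$. If $k\leq K$ and $g$ is unipotent, then $(g-1)^{2K}$ kills $W_{k-1}$. The matrix $\mat{1+p}001$ and its inverse act diagonally on $W_{k-1}$ with eigenvalues $(1+p)^i$, $|i|<k$. Therefore the functionals in
\begin{equation*}
\bigoplus_{f\in\mathcal F_\B}V_{k_f-1}\otimes\rho_f^U\subset Y^*,
\end{equation*}
provided by lemma \ref{lem:embed}, factor through $Y'$.

The element $\beta_2$ is a monic polynomial in $b_2$ of degree $2K-1$ with roots in $p\Z_p$. Hence $b_2^{3K}\in(p^K,\beta_2)$ in $\OO[b_2]$. Since $b_3^q\equiv(1+b_3)^q-1\pmod p$, the binomial theorem gives $b_3^{3Kq}\in(p^K,\beta_3)$ in $\OO[b_3]$. Thus $Y'/p^KY'$ is a quotient of $Y/Y_{3q}$. In particular the compact module $Y'$ is finitely generated over $\OO$. Its rank is at least $(p-1)\sum_f(2k_f-1)$, and the length of $Y'/p^KY'$ is at least $K$ times its rank.
\end{proof}

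\subsection{Proof of theorem \ref{thm:reg}}
Lemma \ref{lem:box} with $i=3p^{\nu-1}$ and lemma \ref{lem:lower} give
\begin{equation*}
\sum_{f\in\mathcal F_\B}(2k_f-1)\ll K^2p^{\nu-2}\ell_\B.
\end{equation*}
It remains to sum over $\B$ and apply lemma \ref{lem:ell}.\qed

\section{Central zeros: irregular blocks}\label{sec:irregular}

Here we bound the number of all forms, whatever their central value.

\begin{thm}\label{thm:irr}
For $\nu\geq2$, the number of $f\in H^*_{2k}(p^\nu)$ that do not belong to a regular block is $O(kp^{\nu-1})$.
\end{thm}
\begin{proof}
Let $M'$ be the sum of the components of $M$ in the irregular blocks. Let $\sigma$ be an irreducible representation of $G_0$ with $M'(\sigma)\neq0$. A copy of $\sigma$ in $(M')^\vee$ generates a representation of $G$ of finite length, and it embeds in each irreducible quotient of this representation. So $\sigma$ embeds in a member of an irregular block. If $2j\not\equiv i\pmod{p-1}$ for $|i|\leq12$, then both $j$ and $-1-j$ satisfy \eqref{eq:regular}, and every $\pi(j,\lambda)$ lies in a regular block. Hence there are only $O(1)$ possibilities for $\sigma$. For each of them $\dim M'(\sigma)\leq\dim\sigma\leq p$ by \eqref{eq:MV}.

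Let $V=\Ind_{G_0(p^\nu)}^{G_0}W_{k-1}$. The new vectors of the forms in question give linearly independent maps $M'(V)\to E$. So their number is at most
\begin{equation}\label{eq:irr}
\dim M'(V/pV)\leq\sum_\sigma[V/pV:\sigma]\dim M'(\sigma),
\end{equation}
where brackets denote the multiplicity of a composition factor.

The representation $V/pV$ is induced from the representation
\begin{equation*}
\F[I/G_0(p^\nu)]\otimes_\OO W_{k-1}
\end{equation*}
of $I$, whose composition factors are powers of $\omega$. The subgroup of order $p-1$ of $A_0$ fixes one point of $I/G_0(p^\nu)\cong p\Z/p^\nu\Z$ and acts freely on the others. Each $\omega^i$ therefore occurs at most
\begin{equation*}
(2k-1)\left(1+\frac{p^{\nu-1}-1}{p-1}\right)\ll kp^{\nu-2}
\end{equation*}
times. A given $\sigma$ occurs at most twice in $\bigoplus_i\Ind_I^{G_0}\omega^i$. Thus $[V/pV:\sigma]\ll kp^{\nu-2}$, and \eqref{eq:irr} is $O(kp^{\nu-1})$.
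\end{proof}

\section{Summation over weights and primes}\label{sec:end}

We now prove theorem \ref{thm:main}. Theorem \ref{thm:reg} implies that for $i\geq0$
\begin{equation*}
\sum_{2^{i-1}<k\leq2^i}Z_{\mathrm{reg}}(k,p^\nu)\ll2^ip^\nu c(p).
\end{equation*}
Summing over $2^i<2K$ and adding the bound of theorem \ref{thm:irr}, we get
\begin{equation*}
\sum_{k\leq K}Z(k,p^\nu)\ll Kp^\nu c(p)+K^2p^{\nu-1},
\end{equation*}
which is \eqref{eq:main}.

For each odd $r\geq3$ and $X\geq2$ we have
\begin{equation*}
\sum_{X<p\leq2X}v_p(\#\EE_r)\leq\frac{\log\#\EE_r}{\log X}.
\end{equation*}
Hence, by \eqref{def:cp} and lemma \ref{lem:Er},
\begin{equation*}
\sum_{X<p\leq2X}c(p)\ll X+\frac1{X^2\log X}\sum_{r<4X}r^2\log r\ll X.
\end{equation*}
Summation over dyadic intervals gives \eqref{eq:cp} and completes the proof of theorem \ref{thm:main}.

Finally, by \eqref{eq:cp} the primes with $c(p)>\psi(p)^{1/2}\log p$ have relative density zero. For all other primes, and all $\nu\geq2$ and $K\geq\psi(p)\log p$, the proportion of even forms with a central zero is $O(\psi(p)^{-1/2}+p^{-1})$ by \eqref{eq:main}. This proves corollary \ref{cor:main}.

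\end{document}
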